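\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{exmp}{Example}
\numberwithin{equation}{section}

\newcommand{\bE}{\mathbb E}
\newcommand{\bN}{\mathbb N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\bi}{\mathbf i}
\newcommand{\bt}{\mathbf t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ed}{\overset{d}{=}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Tm}{Tm}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Relatively Exchangeable Laws]{Functional Representation of\\ Relatively Exchangeable Laws}
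\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Aldous--Hoover--Kallenberg theorem is extended from the symmetric group to automorphism groups of homogeneous structures. Let $M$ be $\omega$-categorical, without algebraicity and with weak elimination of imaginaries. We show that every $\mathrm{Aut}(M)$-invariant random array, of any dimension, is a local function of iid variables indexed by finite sets and of an arbitrary Skolem expansion of $M$. The expansion can be dropped if one-point extensions of $M$ can be sampled locally. For amenable automorphism groups this condition is also necessary. The representation theorem therefore holds in its classical form for all free amalgamation classes in finite languages, including the triangle-free graphs, which answers a question of Braunfeld, Jahel and Marimon. It also holds for partial orders and for integer metric spaces of bounded diameter. In these cases every ergodic measure-preserving action of the automorphism group is a factor of a generalized Bernoulli shift. The proof rests on a higher-order conditional independence theorem for systems of elementary substructures.
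\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group of permutations of a countably infinite set $M$ and let $\cX$ be a Borel space. Consider an array $X=(X_{\bi})$ of $\cX$-valued random variables, indexed by the injective tuples $\bi:[n]\to M$, $n\geq0$. It is called \emph{$G$-invariant} if $(X_{g\bi})_{\bi}\ed X$ for all $g\in G$. There is an obvious way to produce such arrays. Take iid uniform variables $U_c$, indexed by the finite sets $c\subseteq M$, write $\tp(\bi)$ for the $G$-orbit of $\bi$, choose one measurable function for each orbit, and put
\begin{equation}\label{eq:ahk}
X_{\bi}=f_{\tp(\bi)}\big((U_{\bi(e)})_{e\subseteq[n]}\big).
\end{equation}
For the full symmetric group, every invariant law arises in this way. This is the functional representation theorem (FRT) of Aldous, Hoover and Kallenberg \cite{Ald81,Hoo79,Kal05}. The problem of describing invariant laws for smaller groups goes back to Aldous \cite[Problem 12.18]{Ald85}.

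The problem has a statistical reading. A population carries a known structure, for instance a network, and further data are measured on it. One assumes that the law of the data on a finite sample depends only on the known structure on that sample. The question is whether the data can then be \emph{generated} locally. In the language of Borel data structures, Gerstenberg \cite[Conjecture 1]{Ger22} conjectured that they always can. A known example shows that some hypothesis is needed (Example~\ref{ex:two}). This paper finds the hypothesis for known structures that satisfy disjoint amalgamation.

\subsection{Overview of the results}

In the first four items, $G$ is a closed oligomorphic group without algebraicity.
\begin{itemize}
\item Theorem~\ref{thm:main}: all invariant laws have the form \eqref{eq:ahk} if imaginaries are weakly eliminated and one new individual can be added by a local sampling rule. For amenable $G$ these two conditions are necessary and sufficient.
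\item Corollaries~\ref{cor:list} and~\ref{cor:arrays}: the conditions hold for free amalgamation classes, partial orders, bounded integer metric spaces and further classes. For these, we obtain all invariant arrays and all ergodic measure-preserving actions of $G$.
\item Theorem~\ref{thm:skolem}: weak elimination of imaginaries alone gives an FRT in which $\tp(\bi)$ is replaced by the type of $\bi$ in a Skolem expansion. The expansion does not depend on the law to be represented.
\item Theorem~\ref{thm:indep}: the underlying independence theorem, valid in every measure-preserving action.
\item Theorem~\ref{thm:closure}: an FRT for groups with algebraicity, when unions of algebraically closed sets are closed. It includes hierarchical exchangeability.
\end{itemize}

\subsection{Related work}

Kallenberg's theorem on contractable arrays \cite{Kal92} gives \eqref{eq:ahk} for $\mathrm{Aut}(\mathbb Q,<)$. Crane and Towsner \cite[Theorem 3.2]{CT18a} and Ackerman \cite{Ack15} proved \eqref{eq:ahk} for structures with disjoint $n$-amalgamation for all $n$, such as the random graph. Their method is to make $M$ itself an exchangeable random structure and apply the classical theorem. Their hypothesis excludes forbidden configurations such as triangles. Without it, \cite{CT18a} gives a non-local representation, in which $X_{\bi}$ depends on a whole initial segment of an enumeration of $M$. Trees, directed acyclic graphs and equivalence relations are treated in \cite{AP14,JLSY21,CT18b}.

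For general $\omega$-categorical structures without algebraicity and with weak elimination of imaginaries, Jahel and Tsankov \cite{JT22} settled the one-dimensional case, that is, de~Finetti's theorem. See \cite{Tsa24,BJJ25} for extensions. Braunfeld, Jahel and Marimon \cite{BJM24} proved, under a combinatorial overlap condition, that invariant arrays of dimension below the arity of $M$ are exchangeable. They ask \cite[Question 7.4]{BJM24} whether a representation holds for free amalgamation classes in arbitrary dimension, and in particular for the generic triangle-free graph. Corollary~\ref{cor:list} answers this affirmatively.

\subsection{The main ingredients of the proofs}

The passage from a conditional independence property to an FRT is classical, see \cite[Chapter 7]{Kal05}. The independence property is usually obtained by conditioning on infinitely many extra individuals that resemble the given ones. Over the generic triangle-free graph this fails, because a new vertex added in an invariant way has no neighbours in $M$. We show that no resemblance is needed: \emph{any} system of elementary substructures with the correct intersections will do.

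The starting point is the pairwise independence theorem of \cite{JT22}. We use it to show that replacing individuals by twins produces a canonical law. This law is an iterated relatively independent joining, in the manner of the cube measures of \cite{HK05,Hos09}. Pairwise independence, applied to this law, then allows a finite set to be moved relative to the extra individuals without changing the norms of the relevant conditional expectations. We also use Aldous's shell $\sigma$-field \cite{Ald85} and the box inequality \cite{Gow07}. Systems of models indexed by a power set come from stability theory \cite{She90}. The classical FRT is not used.

\subsection{Notations}

Finite sets of IDs are denoted by $a,b,c$, and $[n]=\{1,\dots,n\}$. We write $A+v$ for $A\cup\{v\}$. As in \cite{Ger22}, a \emph{Borel data structure} (BDS) $D$ consists of Borel spaces $D_a$ and measurable maps $D[\tau]:D_a\to D_b$, one for each injection $\tau:b\to a$, forming a contravariant functor. For countable $A$, the space $D_A$ is the projective limit of the $D_a$ with $a\subseteq A$ finite. Restriction to a subset is written $x|_b$, and $x|_{\bi}=D[\bi](x)$ for an injective tuple $\bi$. The randomizer is the BDS $R_a=[0,1]^{2^a}$, and $U=(U_c)_{c\subseteq a}$ is uniform on it.

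For a permutation group $G$ on $M$, the pointwise stabilizer of $A$ is $G_A$. We use \emph{Neumann's lemma} \cite[Lemma 4.2.1]{Hod93}: if all orbits of a group are infinite, then any finite set can be moved off any other finite set.

\section{Main definitions and results}

\begin{definition}[Amalgamation structure]
A BDS $E$ is an \emph{amalgamation structure} if every $E_a$ is finite and non-empty, $|E_\emptyset|=1$, and any $x\in E_a$, $y\in E_b$ with $x|_{a\cap b}=y|_{a\cap b}$ have a common extension in $E_{a\cup b}$.
\end{definition}

By Fra\"iss\'e's theorem \cite[Section 7.1]{Hod93} there are a countably infinite set $M$ and $\fm\in E_M$, unique up to isomorphism, such that every one-point extension of every finite restriction of $\fm$ is realized in $M$. Let $G$ be the automorphism group of $\fm$. The orbit $\tp(\bi)$ of an injective $n$-tuple is identified with $\fm|_{\bi}\in E_{[n]}$. Thus $G$ is \emph{oligomorphic}: it has finitely many orbits on each $M^n$. It also has \emph{no algebraicity}: for finite $A$, all orbits of $G_A$ on $M\setminus A$ are infinite. Every closed group with these two properties comes from an amalgamation structure.

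We say that $E$ \emph{weakly eliminates imaginaries} if
\begin{equation}\label{eq:wei}
\langle G_A,G_B\rangle=G_{A\cap B}\qquad\text{for all finite }A,B\subseteq M.
\end{equation}
In the absence of algebraicity this agrees with the model-theoretic notion \cite[Section 1]{BJJ25}. A simple test is given in Lemma~\ref{lem:prim}.

\begin{definition}[Natural kernels and samplers]
Let $F$ and $D$ be BDS. A \emph{natural kernel} from $F$ to $D$ consists of probability kernels $\kappa_a$ from $F_a$ to $D_a$ such that
\[
\kappa_b(F[\tau]x)=\kappa_a(x)\circ D[\tau]^{-1}
\]
for all injections $\tau:b\to a$ and all $x\in F_a$. A \emph{sampler} from $F$ to $D$ consists of measurable maps $\eta_a:F_a\times R_a\to D_a$ such that, for all $\tau:b\to a$ and \emph{every} $x\in F_a$,
\begin{equation}\label{eq:sampler}
D[\tau]\,\eta_a(x,U)=\eta_b\big(F[\tau]x,R[\tau]U\big)\quad\text{almost surely.}
\end{equation}
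The \emph{law} of a sampler is the natural kernel that sends $x$ to the law of $\eta_a(x,U)$. An amalgamation structure $E$ \emph{has the relative FRT} if every natural kernel from $E$ to any BDS is the law of a sampler.
\end{definition}

By Kolmogorov's theorem, natural kernels extend to countable sets of IDs. For $F=E$, homogeneity shows that $\kappa\mapsto\kappa_M(\fm)$ is a bijection onto the $G$-invariant laws on $D_M$.

\subsection{The relative FRT}

For $q\in E_{[n]}$ let $E^q$ be the BDS
\[
E^q_a=\{x\in E_{[n]\sqcup a}: x|_{[n]}=q\}.
\]
For $p\in E_{[n+1]}$ put $p^-=p|_{[n]}$.

\begin{definition}[Extension rule]
An \emph{extension rule} for $p\in E_{[n+1]}$ is a natural kernel $\lambda$ from $E^{p^-}$ to $E^p$ such that each $\lambda_a(x)$ is concentrated on extensions of $x$. It is \emph{sampled} if it is the law of a sampler. It is \emph{deterministic} if each $\lambda_a(x)$ is a point mass.
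\end{definition}

So the relation of a new individual to $n$ given ones is prescribed, and the rule decides its relation to all others. Deterministic rules are sampled. In model-theoretic terms, extension rules are invariant Keisler measures over finite sets, and deterministic rules are invariant types.

\begin{theorem}[Relative FRT]\label{thm:main}
For an amalgamation structure $E$ the following are equivalent.
\begin{itemize}
\item[(i)] $E$ weakly eliminates imaginaries, and every $p\in E_{[n+1]}$, $n\geq0$, has a sampled extension rule.
\item[(ii)] $E$ has the relative FRT, and every such $p$ has an extension rule.
\end{itemize}
If $G$ is amenable, then $E$ has the relative FRT if and only if \textup{(i)} holds. If $G$ is extremely amenable, then $E$ has the relative FRT if and only if it weakly eliminates imaginaries.
\end{theorem}

Amenability refers to the topology of pointwise convergence. By \cite{KPT05}, the extremely amenable case is that of Ramsey classes of rigid structures.

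\begin{corollary}\label{cor:list}
The following have the relative FRT, and so do all their finite products:
\begin{itemize}
\item[(1)] all free amalgamation classes in finite relational languages;
\item[(2)] partial orders, total orders and tournaments;
\item[(3)] metric spaces with non-zero distances in $\{1,\dots,d\}$;
\item[(4)] amalgamation structures with disjoint $n$-amalgamation for all $n$.
\end{itemize}
\end{corollary}

Total orders and item (4), which includes tournaments, are the known cases. Item (1) includes $K_n$-free graphs, tetrahedron-free hypergraphs and Henson's digraphs, with no restriction on the number of forbidden structures.

\begin{corollary}\label{cor:arrays}
Suppose that $E$ has the relative FRT.
\begin{itemize}
\item[(a)] An array is $G$-invariant if and only if it has the law of an array of the form \eqref{eq:ahk}. It is ergodic if and only if the functions can be chosen not to depend on $U_\emptyset$.
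\item[(b)] Every continuous ergodic measure-preserving action of $G$ on a standard probability space is a factor of the Bernoulli shift $(U_c)$, indexed by the non-empty finite sets $c\subseteq M$.
\item[(c)] If $G$ is $k$-transitive, then every $G$-invariant array indexed by tuples of length at most $k$ is exchangeable.
\item[(d)] Every extension rule is sampled.
\end{itemize}
\end{corollary}

\begin{exmp}
Let $M$ be the generic triangle-free graph. By (a), the ergodic invariant random graphs on $M$ are exactly the following. Fix two graphons $W_0,W_1$. Given $(U_{\{i\}})_{i\in M}$, join $i$ and $j$ independently, with probability $W_1(U_{\{i\}},U_{\{j\}})$ if they are adjacent in $M$ and $W_0(U_{\{i\}},U_{\{j\}})$ otherwise. In any dimension, one can complete \eqref{eq:ahk} by choosing arbitrary functions for the graphs that contain a triangle. Hence every invariant array over $M$ extends to an invariant array over the random graph. This consequence of a positive answer was pointed out in \cite{BJM24}.
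\end{exmp}

\subsection{An FRT without extension rules}

Introduce an $n$-ary symbol $w_p$ for each $p\in E_{[n+1]}$, $n\geq0$. The set $\Tm(a)$ of \emph{terms} is the smallest set that contains the elements of $a$, as variables, and contains the formal expression $w_p(\bt)$ for every injective $n$-tuple $\bt$ of terms. It is countably infinite, injections act on it by renaming variables, and
\[
\Tm(a)\cap\Tm(b)=\Tm(a\cap b).
\]

\begin{definition}[Skolem expansions]
Let $Z_a$ be the set of all $z\in E_{\Tm(a)}$ such that, for every term $w_p(\bt)$,
\begin{equation}\label{eq:skolem}
z|_{\bt}=p^-\quad\Longrightarrow\quad z|_{(\bt,w_p(\bt))}=p.
\end{equation}
Let $\pi_a:Z_a\to E_a$ be restriction to the variables.
\end{definition}

Then $Z$ is a BDS of compact spaces and $\pi$ is a natural transformation. Each $\pi_a$ is onto: add the terms one at a time, subterms first, using amalgamation.

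\begin{theorem}\label{thm:skolem}
Let $E$ be an amalgamation structure that weakly eliminates imaginaries. For every natural kernel $\kappa$ from $E$ to a BDS $D$, the kernel $\kappa\circ\pi$ is the law of a sampler from $Z$ to $D$.
\end{theorem}

For an invariant array $X$ this gives measurable functions $f_n$ such that
\[
X\ed\Big(f_n\big(Z[\bi]z,(U_{\bi(e)})_{e\subseteq[n]}\big)\Big)_{\bi}
\]
for \emph{every} $z\in Z_M$ above $\fm$. If $G$ is amenable, one can draw $z$ from a fixed invariant law. All invariant arrays are then factors of the product of this one law with the Bernoulli shift $(U_c)$.

\subsection{Groups with algebraicity}

Now let $G$ be any oligomorphic group on $M$. A finite set $A$ is \emph{closed} if all orbits of $G_A$ on $M\setminus A$ are infinite. Every finite set lies in a smallest closed set, its algebraic closure $\cl(A)$. For closed sets $C\subseteq A$, a \emph{placement} of $A$ over $C$ is a map $g|_A$ with $g\in G_C$.

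\begin{theorem}\label{thm:closure}
Assume the following.
\begin{itemize}
\item[(C1)] The empty set is closed, and the union of two closed sets is closed.
\item[(C2)] Equation \eqref{eq:wei} holds for closed $A,B$.
\item[(C3)] Types over closed sets have invariant extensions. That is, given closed $C\subseteq A$, one can assign to each closed $B\supseteq C$ a $G_B$-orbit $\Omega_B$ of placements $e$ with $e(A)\cap B=C$, such that $\Omega_{B'}\subseteq\Omega_B$ for $B\subseteq B'$ and $\Omega_{gB}=g\Omega_B$ for $g\in G_C$.
\end{itemize}
Then every $G$-invariant array, restricted to the tuples that enumerate closed sets, has the law of an array of the form \eqref{eq:ahk}.
\end{theorem}

For example, let $M$ consist of the non-root vertices of finitely many infinitely branching rooted trees of finite depth, and let $G$ be the product of their automorphism groups. A finite set is closed if it contains the non-root ancestors of its elements. The placements with $e(A)\cap B=C$ form a single $G_B$-orbit, which gives (C3) and, with Neumann's lemma, (C2). This is the setting of \cite{AP14}.

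\section{Examples and constructions}

\begin{remark}[Building samplers]\label{rem:order}
A uniform variable can be split measurably into countably many independent ones. Hence samplers can be composed, and the law of the composition is the composition of the laws. Condition \eqref{eq:sampler} is preserved because it is required for every input.

Also, it suffices to define a sampler on \emph{ordered} finite sets and to check \eqref{eq:sampler} for increasing injections. Indeed, one can order $a$ by comparing variables split off from the $U_{\{i\}}$, and use an arbitrary value in case of ties. The resulting law is the average over all orders. An ordered set $b$ is canonically identified with $[|b|]$, so arbitrary choices need only be made once for each size.
\end{remark}

\begin{lemma}\label{lem:prim}
Let $E$ be an amalgamation structure. Then \eqref{eq:wei} holds if and only if, for every finite $C$, the group $G_C$ is primitive on each of its orbits $O\subseteq M\setminus C$.
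\end{lemma}

\begin{proof}
Assume \eqref{eq:wei}. A subgroup of $G_C$ that properly contains $G_{C+u}$ also contains a conjugate $G_{C+v}$ with $v\neq u$, so it equals $G_C$. This is primitivity.

Conversely, let $u,v\notin C$ be distinct. The subgroup $G_{C+u}$ is maximal in $G_C$, and $G_{C+v}$ moves $u$, so these two groups generate $G_C$. Put $H=\langle G_A,G_B\rangle$. We show $G_C\leq H$ for $A\cap B\subseteq C\subseteq A\cup B$ by downward induction on $C$. This is clear if $C$ contains $A$ or $B$. Otherwise take $u\in A\setminus C$ and $v\in B\setminus C$. They are distinct, and $G_{C+u},G_{C+v}\leq H$ by induction.
\end{proof}

Examples~\ref{ex:free}--\ref{ex:prod} verify condition (i) of Theorem~\ref{thm:main}, and so derive Corollary~\ref{cor:list} from it. In them, $O$ is as in Lemma~\ref{lem:prim}, $\sim$ is a $G_C$-invariant equivalence relation on $O$ other than equality, and $r$ is an orbit of pairs of distinct equivalent points.

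\begin{exmp}[Free amalgamation]\label{ex:free}
Here two structures can be amalgamated by taking their union, with no further relations. The free amalgam of $p$ and $x$ over $[n]$ is a deterministic extension rule.

Call a pair in $O$ \emph{free} if its points are freely amalgamated over $C$. The free pairs form one orbit. Take $(u,v)\in r$, and amalgamate $u$ freely with a copy $u'$ of itself over $C+v$. Then $u\sim v\sim u'$ and $(u,u')$ is free. So all free pairs are equivalent. Any two points of $O$ have a common free partner, so $\sim$ has one class.
\end{exmp}

\begin{exmp}[Orders and tournaments]
The following extension rules are deterministic. For partial orders, take the transitive closure of $p\cup x$. For total orders, put the new point directly above its predecessor in $[n]$, or at the bottom if it has none. For tournaments, let it beat every point of $a$.

These classes are binary and closed under substituting a structure for a point. Given distinct $u,v\in O$, substitute $\{u,v\}$ for the first point of a pair in $r$. Then substitute the resulting three-point structure for $u$ in $C+u$. This produces $w\in O$ with $(u,w),(v,w)\in r$, so $u\sim v$.
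\end{exmp}

\begin{exmp}[Metric spaces]
The shortest-path amalgam of $p$ and $x$, truncated at $d$, is a deterministic rule. The orbit $O$ is itself the generic integer metric space of diameter $\min(d,2\operatorname{dist}(O,C))$. If the pairs in $r$ have distance $\ell$, a triangle with sides $\ell,\ell,1$ shows that points at distance $1$ are equivalent. Hence all points of $O$ are equivalent.
\end{exmp}

\begin{exmp}[Disjoint $n$-amalgamation for all $n$]
This means that every compatible family of structures on the proper subsets of a finite set has a common extension. Given $p$ and $x$, fill in the sets $\{n+1\}\sqcup c\sqcup b$, where $c\subseteq[n]$ and $\emptyset\neq b\subseteq a$, in order of size. With $a$ ordered, always take the first compatible structure in a fixed enumeration. By Remark~\ref{rem:order} this gives a sampled rule. For distinct $u,v\in O$, filling in sets in the same way produces $w$ with $(u,w),(v,w)\in r$.
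\end{exmp}

\begin{exmp}[Products]\label{ex:prod}
Condition (i) passes from $E$ and $E'$ to $E\times E'$. Extension rules are applied in each factor independently.

For primitivity, work first in one factor, with any orbit $r$ of pairs of distinct points of $O$. Consider walks whose steps lie alternately in $r$ and $r^{-1}$. Being joined by such a walk of even length is an invariant equivalence relation. It is not equality, since there is no algebraicity, so it has one class. Walks can be lengthened by going back and forth. Their inner points can be made distinct from all others by moving them one at a time, keeping $C$ and the two neighbours fixed. Superposing two such walks of equal length proves primitivity in the product.
\end{exmp}

\begin{exmp}[Two-graphs]\label{ex:two}
The following random expansion is studied in \cite{BJM24}. For a graph $y$ let $\delta y$ be the set of triples that span an odd number of edges, and let $E_a$ be the set of all $\delta y$ with $y$ a graph on $a$. This is an amalgamation structure. Its group is $2$-transitive, and a point stabilizer is the automorphism group of the random graph. So $E$ weakly eliminates imaginaries, and Theorem~\ref{thm:skolem} applies.

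The uniform law on $\{y:\delta y=x\}$ defines a natural kernel from $E$ to graphs. Since $|E_a|=1$ for $|a|\leq2$, the edges produced by a sampler cannot depend on $x$. Hence the relative FRT fails. The uniform laws on the $E_a$ form an exchangeable law of full support, so the same example contradicts both parts of \cite[Conjecture 1]{Ger22}.
\end{exmp}

\section{Pairwise independence and twins}\label{sec:twins}

In this section and the next, $G$ is an oligomorphic group on $M$ that has no algebraicity and satisfies \eqref{eq:wei}. These assumptions pass to $G_{\{v\}}$ acting on $M\setminus\{v\}$.

A \emph{system} is a Borel probability space on which $G$ acts by measurable, measure-preserving maps. For finite $A$ let $\cF_A$ be the $\sigma$-field of events that are invariant, up to null sets, under each element of $G_A$. For infinite $N$ let $\cF_N$ be generated by the $\cF_A$ with $A\subseteq N$ finite. An \emph{embedding} of a finite set $S\subseteq M$ is a map $e=g|_S$ with $g\in G$. If $f$ is $\cF_S$-measurable, then $ef:=gf$ is well defined almost surely and is $\cF_{eS}$-measurable.

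The first lemma is \cite[Theorem 3.4]{JT22}. We include a short proof, which needs no continuity of the action. Weak limit points are used in a similar way in \cite{CH21}.

\begin{lemma}\label{lem:pair}
If $A$ is finite, $B\subseteq M$ and $f\in L^2(\cF_A)$, then $\bE[f|\cF_B]=\bE[f|\cF_{A\cap B}]$.
\end{lemma}

\begin{proof}
By martingale convergence we may assume that $B$ is finite. Put $C=A\cap B$. Choose $g_n\in G_B$ such that the sets $g_nA\setminus C$ are pairwise disjoint and $g_nf$ converges weakly to some $f^*$. Then $\bE[f^*|\cF_B]=\bE[f|\cF_B]$, so it suffices to show that $G_C$ fixes $f^*$.

Since $G$ is oligomorphic, the inner products $\langle gf,g'f\rangle$ take finitely many values. So do their iterated limits $\langle gf^*,f^*\rangle$. Hence there is $\delta>0$ such that $\|gf^*-f^*\|_2<\delta$ implies $gf^*=f^*$. By Mazur's lemma, two disjoint finite blocks of the sequence $(g_nf)$ have convex combinations at distance less than $\delta/2$ from $f^*$. These combinations are fixed by $G_{W_1}$ and $G_{W_2}$ respectively, where $W_1,W_2$ are finite and $W_1\cap W_2=C$. Both groups therefore fix $f^*$, and they generate $G_C$.
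\end{proof}

\begin{definition}[Twin map]
Let $S\subseteq M$ and $J\neq\emptyset$ be finite. An injection $t:S\times J\to M$ is a \emph{twin map} for $S$ if
\begin{itemize}
\item[(T1)] for every $\omega\in J^S$, the map $t_\omega:v\mapsto t(v,\omega(v))$ is an embedding;
\item[(T2)] for every $v\in S$, the points $t(v,j)$, $j\in J$, lie in one orbit of the pointwise stabilizer of $t((S\setminus\{v\})\times J)$.
\end{itemize}
\end{definition}

A twin map remains one if $S$ or $J$ is made smaller, if $J$ is permuted separately for each $v$, or if an element of $G$ is applied. In particular, for a distinguished $0\in J$ we can \emph{normalize} it so that $t(v,0)=v$ for all $v$.

\begin{lemma}\label{lem:twin}
Twin maps exist for all $S$ and $J$. If $\phi$ is a bounded $\cF_S$-measurable random vector, then the joint law of $(t_\omega\phi)_{\omega\in J^S}$ does not depend on the twin map $t$.
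\end{lemma}

\begin{proof}
\emph{Existence.} Treat the points $v\in S$ in turn. Replace $v$ by a large finite subset $P_v$ of its orbit under the stabilizer of all other points present. This gives disjoint sets $P_v$ all of whose transversals are embeddings of $S$. Order each $P_v$. For fixed $v$, colour each choice of one point of $P_v$ and of $|J|$ points of every other $P_u$ by the orbit of the resulting tuple. By the product Ramsey theorem there are subsets of size $|J|$ on which all these colourings are constant. They define a twin map.

\emph{Uniqueness.} It suffices to show that
\[
Q=\bE\Big[\prod_{l}t_{\omega_l}f_l\Big]
\]
does not depend on $t$, for finitely many $f_l\in L^\infty(\cF_S)$ and $\omega_l\in J^S$. We use induction on $|S|$, for all groups and systems at once. The case $S=\emptyset$ is trivial.

Normalize $t$ and fix $v\in S$. The restriction $t'$ of $t$ to $(S\setminus\{v\})\times J$ is a twin map for the group $G_{\{v\}}$. Let $W$ be its image, let $\omega_l'$ be the restriction of $\omega_l$, and choose $g_j\in G_W$ with $g_jv=t(v,j)$. Letting $t'$ act through $G_{\{v\}}$, put
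\[
F_j=\prod_{l:\ \omega_l(v)=j}t'_{\omega'_l}f_l\ \in L^\infty(\cF_{W+v}).
\]
Then $Q=\bE[\prod_jg_jF_j]$. By Lemma~\ref{lem:pair}, the $g_jF_j$ are conditionally independent given $\cF_W$, and
\[
\bE[g_jF_j|\cF_W]=\bE[F_j|\cF_W]=\bE[F_j|\cF_{M\setminus\{v\}}].
\]
Let $\nu$ be the joint law of $|J|$ copies of the system that are conditionally independent over $\cF_{M\setminus\{v\}}$, and let $\mathrm{pr}_j$ be the projections. With the diagonal action, $\nu$ is a system for $G_{\{v\}}$, and it does not depend on $t$. We obtain
\[
Q=\int\prod_jF_j\circ\mathrm{pr}_j\,d\nu=\int\prod_lt'_{\omega_l'}\big(f_l\circ\mathrm{pr}_{\omega_l(v)}\big)\,d\nu .
\]
Each $f_l\circ\mathrm{pr}_j$ is fixed by $G_S$. By induction the last integral does not depend on $t'$.
\end{proof}

\begin{lemma}[Replacement]\label{lem:replace}
Let $S,T$ be finite and let $g\in G_{S\cap T}$ satisfy $gS\cap T=S\cap T$. Let $\beta:S\cup T\to gS\cup T$ be the bijection that equals $g$ on $S$ and the identity on $T$. Let $t,t'$ be twin maps for $S\cup T$ and $gS\cup T$, with the same $J$. If $f$ and $h$ are bounded random vectors, measurable for $\cF_S$ and $\cF_T$ respectively, then
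\[
\big(t_\omega f,\ t_\omega h\big)_{\omega\in J^{S\cup T}}\ed\big(t'_{\omega\circ\beta^{-1}}\,gf,\ t'_{\omega\circ\beta^{-1}}\,h\big)_{\omega\in J^{S\cup T}}.
\]
\end{lemma}

Note that $\beta$ need not be an embedding.

\begin{proof}
Take a finite $W\subseteq M$ and a twin map $s$ for $W$. For each embedding $e:S\to W$ put
\[
\Phi_e=\big(s_{\omega\circ e^{-1}}\,ef\big)_{\omega\in J^S},
\]
where $s$ is restricted to $eS\times J$. Define $\Psi_e$ from $h$ in the same way, for embeddings $e:T\to W$.

By Lemma~\ref{lem:twin}, the joint law of these variables does not depend on $s$. The laws are therefore consistent as $W$ grows. They are also invariant under $e\mapsto\gamma e$ for $\gamma\in G$, because $(v,j)\mapsto s(\gamma^{-1}v,j)$ is a twin map for $\gamma W$. Kolmogorov's theorem gives a new system that carries $\Phi_e$ and $\Psi_e$ for all embeddings into $M$, with $\gamma\Phi_e=\Phi_{\gamma e}$ and $\gamma\Psi_e=\Psi_{\gamma e}$.

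Apply Lemma~\ref{lem:pair} in this system. Both $\Phi_{\mathrm{id}}$ and $g\Phi_{\mathrm{id}}$ are conditionally independent of $\Psi_{\mathrm{id}}$ given $\cF_{S\cap T}$. They have the same conditional law, since $g\in G_{S\cap T}$. Hence $(\Phi_{\mathrm{id}},\Psi_{\mathrm{id}})\ed(g\Phi_{\mathrm{id}},\Psi_{\mathrm{id}})$, which is the claim.
\end{proof}

\section{Higher-order independence}

\subsection{Frames and their arrays}

A \emph{frame} $\mathbf V=(V;V_1,\dots,V_k)$ is a finite set $V\subseteq M$ with $k\geq1$ subsets. Put
\[
\cB_{\mathbf V}=\bigvee_{i=1}^k\cF_{V_i\cup(M\setminus V)}.
\]
For $\eps\in\bN_0^k$ and $v\in V$, let $\omega_\eps(v)\in\bN_0^k$ be obtained from $\eps$ by replacing $\eps_i$ with $0$ whenever $v\in V_i$. Let $\phi$ be a bounded $\cF_V$-measurable random vector. For a twin map $t$ with $J=\{0,\dots,n\}^k$, consider $(t_{\omega_\eps}\phi)_{\eps\in J}$. By Lemma~\ref{lem:twin} these laws are consistent in $n$, so they define the law of an array
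\[
Y^\phi=(Y^\phi_\eps)_{\eps\in\bN_0^k}.
\]
This array is separately exchangeable. Indeed, permuting the values of $\eps_i$ amounts to permuting $J$ for each $v\notin V_i$. If $\phi$ is $\cF_{V_i}$-measurable, then $Y^\phi_\eps$ does not depend on $\eps_i$.

The next lemma is a fact about classical arrays.

\begin{lemma}\label{lem:shell}
Let $(Y_\eps,H^1_\eps,\dots,H^k_\eps)_{\eps\in\bN_0^k}$ be a bounded separately exchangeable array with values in $\mathbb R^{k+1}$, such that $H^i_\eps$ does not depend on $\eps_i$. Put $u_\eps=Y_\eps-\bE[Y_\eps\,|\,Y_\delta,\delta\neq\eps]$. Then $\bE[u_0H^1_0\cdots H^k_0]=0$.
\end{lemma}

\begin{proof}
Let $\eps'\neq\eps$, say $\eps_i'\neq\eps_i$. In the conditional expectation that defines $u_{\eps'}$, omit all $Y_\delta$ with $\delta_i=\eps_i$. By exchangeability its $L^2$-norm does not change, so the conditional expectation does not change either. Thus $u_{\eps'}$ is a function of $(Y_\delta)_{\delta\neq\eps}$. It follows that any non-empty product of entries of $u$ with distinct indices has mean zero.

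We may assume $|H^i|\leq1$. Applying the Cauchy--Schwarz inequality once in each coordinate gives the box inequality
\[
\Big|n^{-k}\sum_{\eps\in[n]^k}u_\eps\prod_iH^i_\eps\Big|^{2^k}\leq n^{-2k}\sum_{\eps^0,\eps^1\in[n]^k}\ \prod_{\sigma\in\{0,1\}^k}u_{(\eps_1^{\sigma_1},\dots,\eps_k^{\sigma_k})}.
\]
Only summands with $\eps_i^0=\eps_i^1$ for some $i$ can have non-zero mean, so the right side has mean $O(1/n)$. The average on the left has mean $\bE[u_0\prod_iH^i_0]$ for every $n$. Jensen's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:law}
The law of $\bE[\phi|\cB_{\mathbf V}]$ depends only on the law of the array $Y^\phi$.
\end{lemma}

\begin{proof}
First let $\phi$ be real. For each $n$ take a normalized twin map $t$ with $J=\{0,\dots,n\}^k$, and put
\[
\phi_n=\bE\big[\phi\,\big|\,t_{\omega_\eps}\phi,\ \eps\in J\setminus\{0\}\big].
\]
We claim that $\phi_n\to\bE[\phi|\cB_{\mathbf V}]$ in $L^2$. If $\eps_i\neq0$, then $t_{\omega_\eps}(V)\cap V\subseteq V_i$. So $\phi_n$ is a conditional expectation of $\phi$ on a sub-$\sigma$-field of $\cB_{\mathbf V}$. By martingale convergence, $\|\phi_n\|_2\to\|\bar Y\|_2$, where $\bar Y=\bE[Y^\phi_0\,|\,Y^\phi_\eps,\eps\neq0]$. It therefore suffices to prove
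\begin{equation}\label{eq:norm}
\|\bE[\phi|\cB_{\mathbf V}]\|_2\leq\|\bar Y\|_2 .
\end{equation}
Let $C\subseteq M\setminus V$ be finite, and let $H$ be a finite sum of products $h_1\cdots h_k$ with $h_i\in L^\infty(\cF_{V_i\cup C})$. Form the joint array of $\phi$ and all these $h_i$ in the frame $(V\cup C;V_1\cup C,\dots,V_k\cup C)$. Enlarging the frame in this way does not change the law of $Y^\phi$. Lemma~\ref{lem:shell} gives
\[
\bE[\phi H]=\bE[Y_0^\phi Y_0^H]=\bE[\bar Y\,Y_0^H]\leq\|\bar Y\|_2\|H\|_2 .
\]
Such $H$ are dense in $L^2(\cB_{\mathbf V})$. This proves \eqref{eq:norm} and the claim.

For a vector $\phi$, apply the claim to each coordinate, using the same twin maps. The joint law of the approximations is determined by the law of $Y^\phi$, and hence so is the law of their limit.
\end{proof}

\subsection{Rich families}

A set $N\subseteq M$ is \emph{rich} if, for every finite $A\subseteq N$, it meets every orbit of $G_A$. The rich sets are the elementary substructures of $M$. By adding points to $A$ one at a time, one sees two further properties. A rich set meets every orbit of $G_A$ on $M\setminus A$ in an infinite set, and every finite set can be moved into it by an element of $G_A$.

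A family $(N_1,\dots,N_k)$ is \emph{rich} if $N_K=\bigcap_{i\in K}N_i$ is rich for every non-empty $K\subseteq[k]$.

\begin{theorem}[Higher-order independence]\label{thm:indep}
Let $(N_1,\dots,N_k)$ be a rich family and let $S\subseteq M$ be finite. Put $S_i=S\cap N_i$ and $\mathbf S=(S;S_1,\dots,S_k)$. In every system and for every $f\in L^\infty(\cF_S)$,
\[
\bE[f\,|\,\cF_{N_1}\vee\dots\vee\cF_{N_k}]=\bE[f\,|\,\cB_{\mathbf S}].
\]
In particular, the left side depends only on the sets $S\cap N_i$.
\end{theorem}

\begin{proof}
We use induction on $k$. For $k=1$, both sides equal $\bE[f|\cF_{S_1}]$ by Lemma~\ref{lem:pair}.

Let $k\geq2$. Fix $\mathbf S$, $f$ and a finite set $C\subseteq M\setminus S$, and put $S_0=\bigcap_iS_i$. Call $g\in G_{S_0}$ \emph{admissible} if $gS\cap C=\emptyset$. A rich family $(L_1,\dots,L_k)$ is \emph{adapted} to $g$ if $C\subseteq L_i$ and $L_i\cap gS=gS_i$ for all $i$. For admissible $g$ put
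\[
\rho(g)=\inf\big\|\bE[gf\,|\,\cF_{L_1}\vee\dots\vee\cF_{L_k}]\big\|_2,
\]
the infimum being over the families adapted to $g$. This number depends only on $g|_S$. Steps 1 and 2 show that
\begin{equation}\label{eq:move}
\rho(g)=\rho(g')\quad\text{if $g,g'$ are admissible and agree on some $S_i$.}
\end{equation}
By symmetry it suffices to take $i=k$ and prove $\rho(g)\leq\rho(g')$. Let $(L'_i)$ be adapted to $g'$.

\medskip
\emph{Step 1: there is a family $(L_i)$ adapted to $g$ such that}
\begin{equation}\label{eq:face}
L_i\cap L_k=L_i'\cap L_k\qquad\text{for all }i\in[k].
\end{equation}
We give labels $\ell(v)\subseteq[k]$ to more and more points, and in the end put $L_i=\{v:i\in\ell(v)\}$. Write $\ell'(v)=\{i:v\in L_i'\}$. We maintain the condition that $k\in\ell(v)$ implies $\ell(v)=\ell'(v)$, which gives \eqref{eq:face}.

Start with $\ell(gs)=\{i:s\in S_i\}$ for $s\in S$, and $\ell(c)=[k]$ for $c\in C$. The condition holds because $g$ and $g'$ agree on $S_k$. A \emph{task} consists of a non-empty $K\subseteq[k]$, a finite set $A$ of points whose labels contain $K$, and an orbit $O$ of $G_A$ on $M\setminus A$. It is carried out as follows.
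\begin{itemize}
\item If $k\in K$, then $A\subseteq L'_K$, so $O\cap L'_K$ is infinite. Choose an unlabelled $v$ in it and set $\ell(v)=\ell'(v)$.
\item If $k\notin K$, choose any unlabelled $v\in O$ and set $\ell(v)=K$.
\end{itemize}
At each stage there are finitely many labelled points and finitely many tasks. So we can arrange that every task is eventually carried out. The resulting family is rich and adapted to $g$.

\medskip
\emph{Step 2: comparison of the two families.} Put $\cA=\bigvee_{i<k}\cF_{L_i}$ and $\cA'=\bigvee_{i<k}\cF_{L'_i}$. Let $T$ be finite with $gS_k\subseteq T\subseteq L_k$. Let $h=(h_1,\dots,h_m)$ be the indicators of a finite $\cF_T$-measurable partition. By \eqref{eq:face} we have $T\subseteq L'_k$, and therefore
\[
gS\cap T=gS_k=g'S\cap T.
\]
The element $g'g^{-1}$ fixes this set pointwise. So Lemma~\ref{lem:replace} applies to $gS$, $T$ and $g'g^{-1}$. Its bijection $\beta$ maps $V=gS\cup T$ to $V'=g'S\cup T$. By adaptedness and \eqref{eq:face}, it carries the frame $\mathbf V=(V;(V\cap L_i)_{i<k})$ to the frame $\mathbf V'=(V';(V'\cap L'_i)_{i<k})$. Hence the array of
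\[
\phi=(gf\cdot h_j,\ h_j)_{j\leq m}
\]
in $\mathbf V$ has the same law as the array of $\phi'=(g'f\cdot h_j,\ h_j)_{j\leq m}$ in $\mathbf V'$. The induction hypothesis and Lemma~\ref{lem:law} give
\[
\bE[\phi|\cA]=\bE[\phi|\cB_{\mathbf V}]\ed\bE[\phi'|\cB_{\mathbf V'}]=\bE[\phi'|\cA'].
\]
Now, with $0/0=0$,
\[
\big\|\bE[gf\,|\,\cA\vee\sigma(h)]\big\|_2^2=\sum_j\bE\bigg[\frac{\bE[gf\cdot h_j|\cA]^2}{\bE[h_j|\cA]}\bigg],
\]
and the same formula holds for $g'$ and $\cA'$. It follows that
\[
\big\|\bE[gf\,|\,\cA\vee\sigma(h)]\big\|_2=\big\|\bE[g'f\,|\,\cA'\vee\sigma(h)]\big\|_2\leq\big\|\bE[g'f\,|\,\cA'\vee\cF_{L_k'}]\big\|_2 .
\]
The supremum of the left side over $T$ and $h$ is $\|\bE[gf|\cA\vee\cF_{L_k}]\|_2$, which is at least $\rho(g)$. Since $(L_i')$ was arbitrary, \eqref{eq:move} follows.

\medskip
\emph{Step 3: $\rho$ is constant.} Let $g$ be admissible. By \eqref{eq:wei}, the groups $G_{S_i}$ generate $G_{S_0}$. So there is a sequence $\mathrm{id}=g_0,g_1,\dots,g_m=g$ in $G_{S_0}$ in which consecutive elements agree on some $S_i$. The set $C$ is disjoint from $S\cup gS$. By Neumann's lemma there is $\alpha\in G_{S\cup gS}$ such that every $\alpha g_jS$ avoids $C$. The elements $\alpha g_j$ are admissible, and consecutive ones still agree on some $S_i$. By \eqref{eq:move},
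\[
\rho(g)=\rho(\alpha g)=\rho(\alpha)=\rho(\mathrm{id}).
\]

\medskip
\emph{Step 4: conclusion.} The rich set $N_{[k]}$ contains $S_0$, so there is $g\in G_{S_0}$ with $C\subseteq gN_{[k]}$. Then $gS\cap C\subseteq g(S\cap N_{[k]})=S_0$. Since $C$ avoids $S_0$, the element $g$ is admissible, and $(gN_i)$ is adapted to it. Therefore
\[
\Big\|\bE\Big[f\,\Big|\bigvee_i\cF_{N_i}\Big]\Big\|_2=\Big\|\bE\Big[gf\,\Big|\bigvee_i\cF_{gN_i}\Big]\Big\|_2\geq\rho(g)=\rho(\mathrm{id})\geq\Big\|\bE\Big[f\,\Big|\bigvee_i\cF_{S_i\cup C}\Big]\Big\|_2 .
\]
As $C$ increases to $M\setminus S$, the right side tends to $\|\bE[f|\cB_{\mathbf S}]\|_2$. Since $\bigvee_i\cF_{N_i}\subseteq\cB_{\mathbf S}$, the two conditional expectations coincide.
\end{proof}

\section{Proofs of the FRTs}

\subsection{Sampling from a Skolem expansion}

\begin{proof}[Proof of Theorem~\ref{thm:skolem}]
Fix a finite set $a$ and $z\in Z_a$. By \eqref{eq:skolem}, $z$ realizes all one-point extensions of its finite restrictions. So we may identify $(\Tm(a),z)$ with $(M,\fm)$. Again by \eqref{eq:skolem}, $\Tm(b)$ is rich for every $b\subseteq a$. Consider the system $D_M$ with the law $\kappa_M(\fm)$. Let $X_b$ be the restriction of its random element to $\Tm(b)$.

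We have $\sigma(X_b)=\cF_{\Tm(b)}$ up to null sets. One inclusion is clear. For the other, let $A\subseteq\Tm(b)$ be finite and $f\in L^2(\cF_A)$. Approximate $f$ by a function $f'$ of the restriction to a finite set $B$. Choose $g\in G_A$ with $gB\subseteq\Tm(b)$. Then $gf'$ is a function of $X_b$, and $\|f-gf'\|_2=\|f-f'\|_2$.

Let $\emptyset\neq b\subseteq a$. The families $(\Tm(a\setminus\{i\}))_{i\in b}$ and $(\Tm(b\setminus\{i\}))_{i\in b}$ are rich, and they have the same intersections with $\Tm(b)$. By Theorem~\ref{thm:indep} they give the same conditional expectations on $L^\infty(\cF_S)$ for every finite $S\subseteq\Tm(b)$, and hence on $L^2(\cF_{\Tm(b)})$. This means that
\begin{equation}\label{eq:ci}
X_b\text{ is conditionally independent of }(X_c)_{c\subseteq a,\ c\not\supseteq b}\text{ given }(X_c)_{c\subsetneq b}.
\end{equation}

Kernels between Borel spaces can be disintegrated measurably in the parameter, and can be realized as functions of one uniform variable; see \cite[Chapter 1]{Kal17}. So for each $n$ there is a measurable map
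\[
\varphi_n:Z_{[n]}\times\prod_{c\subsetneq[n]}D_{\Tm(c)}\times[0,1]\to D_{\Tm([n])}
\]
with the following property. For $a=[n]$ and every $z\in Z_{[n]}$, the law of $\varphi_n(z,y,U_{[n]})$ is a version of the conditional law of $X_{[n]}$ given $(X_c)_{c\subsetneq[n]}=y$.

Now let $a$ be ordered and $z\in Z_a$. Identifying each $b\subseteq a$ with $[|b|]$, define recursively
\[
\tilde X_b=\varphi_{|b|}\big(z|_{\Tm(b)},(\tilde X_c)_{c\subsetneq b},U_b\big).
\]
List the subsets of $a$ by non-decreasing size. No set listed before $b$ contains $b$, and by naturality the law of $X_b$ depends only on $z|_{\Tm(b)}$. So \eqref{eq:ci} and induction along the list give $(\tilde X_b)_{b\subseteq a}\ed(X_b)_{b\subseteq a}$.

In particular, $\tilde X_a$ restricts to $\tilde X_b$ almost surely. Hence $\eta_a(z,U)=\tilde X_a|_a$ satisfies \eqref{eq:sampler} for increasing injections. Its law is $\kappa_a(\pi_az)$ for every order on $a$. Remark~\ref{rem:order} completes the proof.
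\end{proof}

\subsection{Consequences of the relative FRT}

\begin{proof}[Proof of Corollary~\ref{cor:arrays}]
(a) Arrays of the form \eqref{eq:ahk} are clearly invariant. Conversely, an invariant array defines a natural kernel from $E$ to the BDS of arrays indexed by injective tuples. Let $\eta$ be a sampler with this law. For $q\in E_{[n]}$ let $f_q(u)$ be the entry of $\eta_{[n]}(q,u)$ at $(1,\dots,n)$. By \eqref{eq:sampler} with $\tau=\bi$, the array \eqref{eq:ahk} has the correct law on every finite set.

Conditioning \eqref{eq:ahk} on $U_\emptyset$ gives invariant laws. If $X$ is ergodic, almost all of them equal the law of $X$, so $U_\emptyset$ can be replaced by a constant. Conversely, $(U_c)_{c\neq\emptyset}$ is ergodic by Neumann's lemma, and so are its factors.

(b) By continuity, each $L^2$-function is nearly fixed by some $G_A$, and is thus close to $L^2(\cF_A)$. So the $\cF_A$ generate the whole $\sigma$-field. For one tuple $\bi$ in each orbit, with image $A$, choose a real variable $X_{\bi}$ that generates $\cF_A$ up to null sets. Put $X_{g\bi}=gX_{\bi}$. The action is isomorphic to the action on this array, and (a) applies.

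(c) For each $n\leq k$ there is only one function in \eqref{eq:ahk}.

(d) Let $\lambda$ be an extension rule for $p\in E_{[n+1]}$. Define a BDS by
\[
D_a=\prod_{\bi:[n]\to a}\big(E^p_{a\setminus\bi([n])}\sqcup\{*\}\big),
\]
with the product over injective tuples and the obvious restriction maps. Given $x\in E_a$, draw the coordinates independently. If $x|_{\bi}=p^-$, regard $x$ as an element of $E^{p^-}_{a\setminus\bi([n])}$ and draw coordinate $\bi$ from $\lambda$. Otherwise let it be $*$. This is a natural kernel, so it is the law of a sampler $\eta$.

For $x\in E^{p^-}_a$, split each $U_b$ into variables $U'_{c\sqcup b}$, $c\subseteq[n]$. Take the coordinate $(1,\dots,n)$ of $\eta_{[n]\sqcup a}(x,U')$. It is almost surely not $*$, and it defines a sampler with law $\lambda$.
\end{proof}

\subsection{Sampling a Skolem expansion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i)$\Rightarrow$(ii). We construct a sampler from $E$ to $Z$ whose output lies above its input almost surely. Composing it with the sampler of Theorem~\ref{thm:skolem} gives the relative FRT.

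For each $p$ fix a sampler $\theta^p$ whose law is an extension rule. Fix also some $p_0\in E_{[1]}$. Number the symbols $w_p$ by positive integers, and let the \emph{weight} of a term be the sum of the numbers of its symbols, counted with multiplicity. For an ordered finite set $a$, order $\Tm(a)$ first by weight and then lexicographically, with variables before symbols. Every term has finitely many predecessors, and these include its proper subterms. The variables come first. Increasing injections of IDs induce increasing injections of terms.

We need iid uniform variables $V_{s,c}$, indexed by a term $s$ and a finite set $c$ of terms. Let $b\subseteq a$ be the set of variables that occur in $s$ or in $c$. We split $V_{s,c}$ off from $U_b$, using one fixed splitting for each size of $b$.

Given $x\in E_a$, define $z$ on successive initial segments of $\Tm(a)$, starting with $x$. Let $s=w_p(\bt)$ be the next term and let $P$ be its set of predecessors.
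\begin{itemize}
\item If $z|_{\bt}=p^-$, regard $z|_P$ as an element of $E^{p^-}_{P\setminus\bt}$ and extend it to $P+s$ by $\theta^p$.
\item Otherwise extend $z|_P$ to $P+s$ by $\theta^{p_0}$.
\end{itemize}
In both cases use $(V_{s,c})_c$ as the randomizer. The result satisfies \eqref{eq:skolem} almost surely.

Let $b\subseteq a$. We check by induction along $\Tm(b)$ that $z|_{\Tm(b)}$ is almost surely the result of the construction for $x|_b$. Steps with $s\notin\Tm(b)$ do not affect this restriction. If $s\in\Tm(b)$, then $\bt$ lies in $\Tm(b)$, so both constructions use the same sampler. By \eqref{eq:sampler}, its output on $(P\cap\Tm(b))+s$ is almost surely its output for the input $z|_{P\cap\Tm(b)}$ and the variables $V_{s,c}$ with $c\subseteq\Tm(b)$. These variables are the same in both constructions. By Remark~\ref{rem:order} we obtain the required sampler.

(ii)$\Rightarrow$(i). The extension rules are sampled by Corollary~\ref{cor:arrays}(d). To prove \eqref{eq:wei}, let $H=\langle G_A,G_B\rangle$, and let $\mathbf a,\mathbf b$ enumerate $A,B$. Take iid uniform variables $\xi_{gH}$, indexed by the countable set $G/H$. Put
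\[
X_{g\mathbf a}=X'_{g\mathbf b}=\xi_{gH}\qquad(g\in G),
\]
and let all other entries of $X$ and $X'$ be zero. The array $(X,X')$ is invariant, so we may assume that it has the form \eqref{eq:ahk}. Then $X_{\mathbf a}=X'_{\mathbf b}$ is a function of $(U_c)_{c\subseteq A}$ and also of $(U_c)_{c\subseteq B}$. By independence it is a function of $(U_c)_{c\subseteq A\cap B}$. For $g\in G_{A\cap B}$ it follows that $X_{g\mathbf a}=X_{\mathbf a}$ almost surely, and so $g\in H$.

For the last two assertions, let $\bi$ have type $p^-$ and image $A$. The extensions of $\fm$ by a new point $*$ such that $(\bi,*)$ has type $p$ form a non-empty compact space. The open subgroup $G_A$ acts on it continuously. By homogeneity, invariant laws on this space are extension rules for $p$, and fixed points are deterministic rules. Open subgroups inherit amenability and extreme amenability. So extension rules exist if $G$ is amenable, and deterministic ones exist if $G$ is extremely amenable.
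\end{proof}

\subsection{Removing algebraicity}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
We encode points of $M$ by pointed sets of IDs and apply Theorem~\ref{thm:main}. Put $I_a=\{(i,c):i\in c\subseteq a\}$. A \emph{chart} on $a$ is an injective partial map $j$ from $I_a$ to $M$ such that $j(I_b)$ is closed for every $b\subseteq a$. Let $E_a$ be the finite set of $G$-orbits of charts on $a$. Injections act by precomposition.

By (C1), charts can be \emph{glued}: if charts on several sets agree on the overlaps and their union is injective, then this union is a chart. By Neumann's lemma, $E$ is therefore an amalgamation structure. Denote its limit by $M'$ and its group by $G'$.

\emph{Extension rules.} Represent $p\in E_{[n+1]}$ by a chart $j_p$, and put $C=j_p(I_{[n]})$ and $A=j_p(I_{[n+1]})$. Represent $x\in E^{p^-}_a$ by a chart $j$ that agrees with $j_p$ on $I_{[n]}$. It is unique up to $G_C$. Let $B$ be its image, take $e\in\Omega_B$, and glue $j$ with $e\circ j_p$. By (C3) this is a well-defined deterministic extension rule.

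\emph{Weak elimination of imaginaries.} We use Lemma~\ref{lem:prim}. Let $c\subseteq M'$ be finite and let $O\subseteq M'\setminus c$ be an orbit of $G'_c$. It is described by a chart $j$ on $c+i$. Put $C=j(I_c)$ and $A=j(I_{c+i})$. Call two placements of $A$ over $C$ \emph{apart} if their images meet exactly in $C$. For placements $e_1,\dots,e_m$ that are pairwise apart, gluing the charts $e_l\circ j$ gives a structure on $c$ and $m$ further points, each of the type of $O$. Call a pair in $O$ \emph{free} if its type over $c$ arises in this way.

Let $\sim$ be an invariant equivalence relation on $O$ other than equality. Gluing shows, as in Example~\ref{ex:free}, that some free pair is equivalent and that any two points have a common free partner. It remains to show that all free pairs are equivalent. This is clear if $A=C$, so assume $A\neq C$.

Let the equivalent free pair be given by $(\mathrm{id}_A,\gamma|_A)$, with $\gamma\in G_C$. By (C2),
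\[
\langle G_A,\gamma\rangle\supseteq\langle G_A,G_{\gamma A}\rangle=G_C .
\]
So the $G_C$-translates of $\{\mathrm{id}_A,\gamma|_A\}$ are the edges of a connected graph on the placements. Join two given placements that are apart by a path $e_0,\dots,e_m$. Move the inner $e_l$ one at a time, by elements that fix the closed set $e_{l-1}(A)\cup e_{l+1}(A)$. This preserves the edges. By Neumann's lemma it can be done so that all the $e_l$ become pairwise apart. Gluing now gives a chain of equivalent points that joins the given free pair.

\emph{Representation.} By Theorem~\ref{thm:main}, $E$ has the relative FRT. Let $X$ be a $G$-invariant array. To a chart $j$ on $a$ assign the law of $(X_{j(\mathbf s)})_{\mathbf s}$, where $\mathbf s$ runs over the injective tuples in $I_a$ and undefined entries get a dummy value. This is a natural kernel on $E$, so it is the law of a sampler $\eta$.

For closed $A\subseteq M$, let $x_A\in E_A$ be the orbit of the chart $(v,\cl\{v\})\mapsto v$, $v\in A$. The $x_A$ are consistent under restriction and equivariant under $G$. For a tuple $\bi=(i_1,\dots,i_n)$ that enumerates $A$, take the entry of $\eta_A(x_A,U)$ at
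\[
\mathbf s=\big((i_1,\cl\{i_1\}),\dots,(i_n,\cl\{i_n\})\big).
\]
These entries have the same joint law as the $X_{\bi}$. When $x_A$ and $\mathbf s$ are pulled back to $[n]$ along $\bi$, they depend only on $\tp(\bi)$. So \eqref{eq:sampler} puts the entries in the form \eqref{eq:ahk}.
\end{proof}

\section{Concluding remarks/outlook}

\begin{remark}[Structures without extension rules]
If some $p$ has no extension rule at all, then $G$ is not amenable and Theorem~\ref{thm:main} does not decide the relative FRT. Theorem~\ref{thm:skolem} still applies under weak elimination of imaginaries. We do not know whether the relative FRT can hold in this situation.
\end{remark}

\begin{remark}[Other groups]
In the proof of Theorem~\ref{thm:indep}, oligomorphy enters through Lemma~\ref{lem:pair} and the existence of twin maps. It is natural to ask whether the results extend to the dissociated groups of \cite{BJJ25}, for which pairwise independence holds by definition. Also, condition (C1) excludes vector spaces, and the present method says nothing about their automorphism groups.
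\end{remark}

\begin{thebibliography}{JLSY21}

\bibitem[Ack15]{Ack15} N.~Ackerman, \emph{Representations of $\mathrm{Aut}(M)$-invariant measures}, arXiv:1509.06170.

\bibitem[Ald81]{Ald81} D.~J.~Aldous, \emph{Representations for partially exchangeable arrays of random variables}, J. Multivariate Anal. 11 (1981).

\bibitem[Ald85]{Ald85} D.~J.~Aldous, \emph{Exchangeability and related topics}, Lecture Notes in Math. 1117, Springer, 1985.

\bibitem[AP14]{AP14} T.~Austin and D.~Panchenko, \emph{A hierarchical version of the de Finetti and Aldous--Hoover representations}, Probab. Theory Related Fields 159 (2014).

\bibitem[BJJ25]{BJJ25} R.~Barritault, C.~Jahel and M.~Joseph, \emph{On dissociated infinite permutation groups}, arXiv:2504.14057.

\bibitem[BJM24]{BJM24} S.~Braunfeld, C.~Jahel and P.~Marimon, \emph{When invariance implies exchangeability (and applications to invariant Keisler measures)}, arXiv:2408.08370.

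\bibitem[CH21]{CH21} A.~Chevalier and E.~Hrushovski, \emph{Piecewise interpretable Hilbert spaces}, preprint, 2021.

\bibitem[CT18a]{CT18a} H.~Crane and H.~Towsner, \emph{Relatively exchangeable structures}, J. Symb. Log. 83 (2018).

\bibitem[CT18b]{CT18b} H.~Crane and H.~Towsner, \emph{Relative exchangeability with equivalence relations}, Arch. Math. Logic 57 (2018).

\bibitem[Ger22]{Ger22} J.~G.~Gerstenberg, \emph{Exchangeable laws in Borel data structures}, arXiv:2208.10667.

\bibitem[Gow07]{Gow07} W.~T.~Gowers, \emph{Hypergraph regularity and the multidimensional Szemer\'edi theorem}, Ann. of Math. 166 (2007).

\bibitem[Hod93]{Hod93} W.~Hodges, \emph{Model Theory}, Cambridge University Press, 1993.

\bibitem[Hoo79]{Hoo79} D.~N.~Hoover, \emph{Relations on probability spaces and arrays of random variables}, preprint, Institute for Advanced Study, 1979.

\bibitem[Hos09]{Hos09} B.~Host, \emph{Ergodic seminorms for commuting transformations and applications}, Studia Math. 195 (2009).

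\bibitem[HK05]{HK05} B.~Host and B.~Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005).

\bibitem[JT22]{JT22} C.~Jahel and T.~Tsankov, \emph{Invariant measures on products and on the space of linear orders}, J. \'Ec. polytech. Math. 9 (2022), 155--176.

\bibitem[JLSY21]{JLSY21} P.~Jung, J.~Lee, S.~Staton and H.~Yang, \emph{A generalization of hierarchical exchangeability on trees to directed acyclic graphs}, Ann. H. Lebesgue 4 (2021), 325--368.

\bibitem[Kal92]{Kal92} O.~Kallenberg, \emph{Symmetries on random arrays and set-indexed processes}, J. Theoret. Probab. 5 (1992).

\bibitem[Kal05]{Kal05} O.~Kallenberg, \emph{Probabilistic Symmetries and Invariance Principles}, Springer, 2005.

\bibitem[Kal17]{Kal17} O.~Kallenberg, \emph{Random Measures, Theory and Applications}, Springer, 2017.

\bibitem[KPT05]{KPT05} A.~S.~Kechris, V.~G.~Pestov and S.~Todor\v{c}evi\'c, \emph{Fra\"iss\'e limits, Ramsey theory, and topological dynamics of automorphism groups}, Geom. Funct. Anal. 15 (2005).

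\bibitem[She90]{She90} S.~Shelah, \emph{Classification Theory}, 2nd ed., North-Holland, 1990.

\bibitem[Tsa24]{Tsa24} T.~Tsankov, \emph{Non-singular and probability measure-preserving actions of infinite permutation groups}, arXiv:2411.04716.

\end{thebibliography}

\end{document}
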